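\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\Pl}{Pl}

\begin{document}

\title[Malle's conjecture for Frobenius extensions]{Malle's conjecture with a power saving for quintic and septic Frobenius extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell\in\{5,7\}$ and let $k$ be a number field containing the $(\ell-1)$-th roots of unity. We prove Malle's conjecture, with an explicit constant and a power saving, for degree $\ell$ extensions of $k$ with group $\F_\ell\rtimes\F_\ell^*$ ordered by a Kummer height. Our main algebraic result parametrizes these extensions by orbits of a symplectic group on a spinor variety. The same count shows that the $\ell$-isogeny Selmer groups of quartic ($\ell=5$) and sextic ($\ell=7$) twists of CM elliptic curves have average size $2$.
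\end{abstract}

\maketitle

\section{Introduction}

Malle \cite{Malle} predicts how many extensions of a number field $k$ have a given Galois group and bounded discriminant. It has since become clear that the natural setting is that of an arbitrary height, in which each tame ramification type receives a positive weight, see \cite{EV,DY}. In this generality the leading constant is predicted by Loughran and Santens \cite{LS}.

Asymptotic formulas are available for abelian groups \cite{Wright}, for $S_3$, $S_4$ and $S_5$ \cite{DH,Bh4,Bh5}, for certain nilpotent groups \cite{KP}, and for many groups whose count is concentrated in a proper normal subgroup \cite{ALOWW,AB}. Our starting point is the following result \cite{FK}.

\begin{theorema}[Fouvry--Koymans]\label{tFK}
There is $c>0$ such that the number of nonic fields with Galois group $\F_3^2\rtimes C_3$ and discriminant at most $X$ is asymptotic to $cX^{1/4}$.
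\end{theorema}

These fields are abelian extensions of a varying cyclic field. The cyclic group acts unipotently, and this is what turns their number into a character sum. When the action has coprime order there is no such formula, and one has to average the torsion in the class group of the cyclic field. For $\F_3\rtimes\F_3^*$ this is the theorem of Davenport and Heilbronn. Here we treat the next two primes.

Let $\ell\in\{5,7\}$, put $h=\ell-1$, and let $\Aff_\ell=\F_\ell\rtimes\F_\ell^*$ act on $\F_\ell$. Let $k$ be a number field containing $\mu_h$, and fix an isomorphism $\iota:\mu_h\to\F_\ell^*$. For a field $K\supseteq k$ and $D\in K^*/K^{*h}$ put $\chi_D(\sigma)=\iota(\sigma(\sqrt[h]D)/\sqrt[h]D)$. The linear part of a continuous homomorphism $\rho:G_K\to\Aff_\ell$ equals $\chi_D$ for a unique $D=D(\rho)$.

For a finite place $v$ of norm $q_v$, let $j_v(D)\in\{0,\dots,h-1\}$ be the residue of $v(D)$ modulo $h$. Fix a real number $w>1$. For $\rho:G_{k_v}\to\Aff_\ell$ define
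\[
H_v(\rho)=\begin{cases}
q_v^{j_v(D(\rho))+w}&\text{if the image of inertia has order divisible by }\ell,\\
q_v^{j_v(D(\rho))}&\text{otherwise.}
\end{cases}
\]
Put $H_v=1$ at the infinite places and $H=\prod_vH_v$. Every automorphism of $\Aff_\ell$ is inner, so $H$ is an invariant of degree $\ell$ extensions of $k$ with group $\Aff_\ell$. Let $N(\Aff_\ell,B)$ count these extensions, up to isomorphism, with $H\le B$.

\begin{theorem}\label{tMain}
There is $\eta=\eta(k,w)>0$ such that
\[
N(\Aff_\ell,B)=c(\Aff_\ell)\,B+O(B^{1-\eta}),
\]
where, with $\zeta_k^*(1)$ the residue of the Dedekind zeta function,
\[
c(\Aff_\ell)=\frac{\zeta_k^*(1)}{h}\prod_{v\mid\infty}\tau_v\prod_{v\nmid\infty}\Bigl(1-\frac1{q_v}\Bigr)\tau_v,
\qquad \tau_v=\frac1{\ell h}\sum_{\rho:G_{k_v}\to\Aff_\ell}\frac1{H_v(\rho)}.
\]
\end{theorem}

This is the expected product of local masses. The ramification type of least weight generates $\Aff_\ell$, so no cyclic resolvent occurs for a positive proportion of the fields.

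The same count applies to elliptic curves. Let $E_D$ be $y^2=x^3+Dx$ if $\ell=5$, and $y^2=x^3+D$ if $\ell=7$. Let $\pi\in\Z[\mu_h]$ be an endomorphism of degree $\ell$.

\begin{theorem}\label{tSelmer}
There is $\eta>0$ such that the average of $|\Sel_\pi(E_D/k)|$ over those $D\in k^*/k^{*h}$ with $\prod_vq_v^{j_v(D)}\le B$ is $2+O(B^{-\eta})$. The full $\ell$-Selmer group of $E_D/k$ vanishes for a set of $D$ of lower density at least $3/4$ if $\ell=5$, and at least $5/6$ if $\ell=7$.
\end{theorem}

For isogenies of degree $3$, compare \cite{BES}.

The counts for $S_3$, $S_4$ and $S_5$ rest on prehomogeneous vector spaces \cite{WY}. We use a flag variety instead. The groups $\mathrm{PGSp}_4$ and $\mathrm{PGSp}_6$ act on the spinor varieties of dimension $10$ and $21$ with an open orbit, and the stabilizer is $\Aff_\ell$. Generic stabilizers for actions of this kind were studied by Rizzoli \cite{Rizzoli}; we prove what we need directly. We were led to the two groups by the finite-dimensional Nichols algebras in \cite{AG}, through the dictionary of \cite{ETW}.

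We count orbits with Bhargava's averaging method \cite{Bh4}, which was used on quadrics in \cite{Ruth,ABS}. The cusp is controlled by a comparison of tangent spaces, and the sieve by the lines on the spinor variety.

Our results have two limitations. We need $\mu_h\subset k$, and we do not treat the ordering by discriminant, for which the involutions have the least weight.

\section{The spinor variety}

\subsection{The open orbit}
Let $W$ be a symplectic space of dimension $h$ and let $G=\mathrm{PGSp}(W)$. Let $V=\mathrm{Sym}^2W$ if $h=4$, and let $V$ be the kernel of the contraction on $\bigwedge^2W$ if $h=6$. This is a faithful orthogonal representation of $G$ of dimension $2\ell$.

The zero weight space $V_0$ for the diagonal torus $T$ is a plane. A Coxeter element acts on it with eigenvalues $\pm i$ if $h=4$, and with the primitive cube roots of unity if $h=6$. Its eigenlines are isotropic, so $V$ is split over $\Q(\mu_h)$.

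Let $X$ be one of the two families of maximal isotropic subspaces $L\subset V$. It is homogeneous under $J=\mathrm{Spin}(V)$, its tangent space at $L$ is $\bigwedge^2L^*$, and $\dim X=\ell h/2=\dim G$. Its Picard group has an ample generator $\OO(1)$ with $\OO(2)=\det L^*$, and $-K_X=\OO(2h)$.

\begin{lemma}\label{lOpen}
Over $\overline k$, the group $G$ has an open orbit $X^\circ$ with stabilizer $\Aff_\ell$. An element of order $h$ in the stabilizer of $L\in X^\circ$ acts on $\det L$ by a primitive $h$-th root of unity.
\end{lemma}

\begin{proof}
Let $\pm\varepsilon_i$ be the weights of $W$ and let $\zeta$ be a primitive $\ell$-th root of unity. Define $u\in T$ by $\varepsilon_i(u)=\zeta^{2^{i-1}}$. On $W$ it has each eigenvalue $\zeta^j\ne1$ once. Its centralizer is $T$, and the normalizer of $\langle u\rangle$ is generated by $T$ and a Coxeter element, which induces a generator of $\Aut\langle u\rangle$.

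For $j\ne0$, the $\zeta^j$-eigenspace $V_j$ is a sum of two weight lines. Choose a line $L_j\subset V_j$, different from these two, for each $j=2^{i-1}$ with $1\le i\le h/2$. Put $L_{-j}=L_j^\perp\cap V_{-j}$, and choose the isotropic line $L_0\subset V_0$ for which
\begin{equation}\label{eL}
L=\bigoplus_{j\in\F_\ell}L_j
\end{equation}
lies in $X$. The torus acts on the choices of $L_j$ through the differences of the two weights in $V_j$. For $h=4$ these are $3\varepsilon_2-\varepsilon_1$ and $3\varepsilon_1+\varepsilon_2$. For $h=6$ they are the cyclic shifts of $-\varepsilon_1+2\varepsilon_2+\varepsilon_3$. In both cases the determinant is $\pm2\ell$. Thus $T$ permutes the spaces \eqref{eL} transitively, with stabilizer $\langle u\rangle$.

The Coxeter element fixes $L_0$, so it also permutes these spaces. Hence, if $\Gamma$ is the stabilizer of $L$, then
\[
N_\Gamma(\langle u\rangle)=\langle u\rangle\rtimes\langle c\rangle\cong\Aff_\ell .
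\]
The element $c$ permutes the $h$ lines $L_j$ with $j\neq0$ cyclically, so it has determinant $-1$ on their sum. With its eigenvalue on $L_0$, this gives a primitive $h$-th root of unity. It remains to prove that $\Gamma=\langle u,c\rangle$.

The preimage of $\Gamma$ acts irreducibly on $W$, so $\Gamma$ is reductive. The element $u$ fixes no non-zero vector in $\mathrm{Lie}\,\Gamma$, whereas every automorphism of a non-zero semisimple Lie algebra does. So $\Gamma^\circ$ is a torus, of dimension at most $h/2$. This dimension is divisible by $h$, because $c$ permutes the eigenvalues of $u$ transitively. Therefore $\Gamma$ is finite and the orbit is open.

In the kernel of $\det L:\Gamma\to\Gm$, the group $\langle u\rangle$ is a self-normalizing Sylow subgroup. Burnside's transfer theorem and the Frattini argument give $\Gamma=N\rtimes\langle u,c\rangle$, with $u$ acting on $N$ without non-trivial fixed points.

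Suppose that a prime $p$ divides $|N|$. There is a unique $u$-stable Sylow $p$-subgroup of $N$ \cite[Theorem 6.2.2]{Gor}. The $p$-torsion $E$ of its center is normalized by $c$, so it has rank at least $h$. For odd $p$ this is impossible, since $E$ then lies in a torus of $G$.

If $p=2$, then $E$ acts faithfully on $L$, because $V\cong L\oplus L^*$. As $u$ permutes the non-trivial characters of $E$ freely, $L$ is a sum of $\ell$ cyclically permuted characters. So $E$ is the group of even sign changes, and contains an element of trace $2(2-\ell)$ on $V$. But an involution of $G$ lifts to an element of $\Sp(W)$ with square $\pm1$, and so has trace $\pm2$ on $V$. Hence $N=1$.
\end{proof}

\subsection{The boundary}
The determinant of the map $\mathrm{Lie}\,G\to T_xX$ is a $G$-invariant section $\delta$ of $-K_X$. Its divisor $\Delta$ has support $X\setminus X^\circ$. Let $\Sigma$ be the singular locus of $\Delta$.

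\begin{lemma}\label{lSlice}
The divisor $\Delta$ is reduced and geometrically irreducible. There are a cocharacter $\lambda$ of $G$ and a morphism $x:\mathbf A^1\to X$, both defined over $k$, with $\lambda(a)x(t)=x(a^ht)$ and the following property. The map
\[
Y:=(G\times\mathbf A^1)/\Gm\longrightarrow X,\qquad [g,t]\longmapsto g\,x(t),
\]
is \'etale, sends $\{t=0\}$ isomorphically onto $\Delta\setminus\Sigma$, and sends $\{t\ne0\}=G/\lambda(\mu_h)$ onto $X^\circ$ with degree $\ell$.
\end{lemma}

\begin{proof}
A component of $\Delta$ is cut out by an $\Sp(W)$-invariant section of some $\OO(d)$, which does not vanish at $L$. A lift of $c$ acts on the fiber of $\OO(1)$ at $L$ with order $2h$. Hence $2h\mid d$, which proves the first claim.

Let $z\in\Delta\setminus\Sigma$. Since $d\delta\ne0$ at $z$, the map $\mathrm{Lie}\,G\to T_zX$ has corank one, and its kernel acts non-trivially on the normal line to $\Delta$. So $\Delta\setminus\Sigma$ is a single orbit, and the stabilizer $Z$ of $z$ acts on the normal line by a surjective character $\nu$ with finite kernel. In particular $Z$ is reductive and $Z^\circ\cong\Gm$.

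A $Z$-stable affine neighborhood of $z$ has an equivariant map to $T_zX$ that is \'etale at $z$. Pulling back a stable complement to $T_z\Delta$, we obtain a curve $x:\mathbf A^1\to X$ with $x(0)=z$, transversal to $\Delta$, on which $Z$ acts through $\nu$. Thus $\ker\nu$ lies in the stabilizer of $x(1)\in X^\circ$.

Let $Z^\circ$ act with weight $e>0$ on the normal line and with weight $m$ on $\OO(2)_z$. Invariance of $\delta$ gives $e=\pm hm$. Since $\mu_e$ embeds in $\Aff_\ell$, we get $e=h$ and $m=\pm1$. A subgroup of order $h$ is self-normalizing in $\Aff_\ell$, so $Z=Z^\circ$. This proves the assertions over $\overline k$.

As $m=\pm1$, the preimage of $Z$ in $\Sp(W)$ is a torus acting faithfully on $\OO(1)_z$. Hence the punctured cone over $\Delta\setminus\Sigma$ is a torsor under $\Sp(W)$, and so has a $k$-point. We may therefore carry out the construction over $k$.
\end{proof}

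The stabilizer of $x(1)$ is $M\rtimes\lambda(\mu_h)$, with $M$ of order $\ell$. Conjugation gives an isomorphism $\mu_h\to\Aut M=\F_\ell^*$. Everything can be defined over $\Q(\mu_h)$, and the two embeddings of this field in $k$ give the two possible isomorphisms. We take the one giving $\iota$. Replacing $x(1)$ by $x(t)$ twists $M$ by $\chi_t$, so after rescaling $t$ the stabilizer of $x(1)$ is the constant group $\Aff_\ell$.

For a field $K\supseteq k$ and $y=g\,x(1)\in X^\circ(K)$, put $\rho_y(\sigma)=g^{-1}\sigma(g)$. We write $\Aut\rho$ for the centralizer of the image of $\rho$.

\begin{theorem}\label{tOrbits}
The map $y\mapsto\rho_y$ is a bijection from $G(K)\backslash X^\circ(K)$ to the set of conjugacy classes of homomorphisms $G_K\to\Aff_\ell$. The stabilizer of $y$ in $G(K)$ is isomorphic to $\Aut\rho_y$, and $D(\rho_{x(t)})=t$.
\end{theorem}

\begin{proof}
Only surjectivity is not formal. By the preceding proof, $-1\in\Sp(W)$ acts by $-1$ on the cone over $X$. So $\GSp(W)=(\Sp(W)\times\Gm)/\{\pm1\}$ acts on this cone, and the stabilizer of a $k$-point above $x(1)$ maps isomorphically onto $\Aff_\ell$. Hence $H^1(K,\Aff_\ell)\to H^1(K,G)$ factors through $H^1(K,\GSp(W))=1$.
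\end{proof}

\subsection{Integral orbits}
From now on $S$ is any sufficiently large finite set of places. It contains the places above $\ell h\infty$, the ring $\OO_S$ is principal, and the preceding constructions extend over $\OO_S$.

Let $v\notin S$. For $y\in X^\circ(k_v)\subset X(\OO_v)$, let $n_v(y)$ be the valuation of $\delta(y)$. Call $y$ \emph{regular} if its reduction lies outside $\Sigma$. Let $A_{v,n}$ be the set of regular $y$ with $n_v(y)=n$. For a $G(\OO_v)$-invariant function $\phi$ and $\rho=\rho_y$, put
\[
O_\rho(\phi)=\sum_{g\in G(k_v)/G(\OO_v)}\phi(g^{-1}y).
\]

\begin{lemma}\label{lLocal}
Let $v\notin S$ and $\rho:G_{k_v}\to\Aff_\ell$.
\begin{enumerate}
\item[(i)] $O_\rho(1_{A_{v,0}})$ is $1$ if $\rho$ is unramified, and $0$ otherwise.
\item[(ii)] Let $n\ge1$. If $n\equiv j_v(D(\rho))\bmod h$, then $O_\rho(1_{A_{v,n}})$ is the number of points of $\F_\ell$ fixed by $\rho$. Otherwise it is $0$.
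\item[(iii)] The class of $\rho$ is represented by a point $y$ with $n_v(y)=O(1)$, uniformly in $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $G\to X^\circ$ is an \'etale $\Aff_\ell$-torsor over $\OO_v$, and $G$-torsors over $\OO_v$ are trivial by Lang's theorem. This gives (i).

By Hensel's lemma, a point of $A_{v,n}$ has a unique lift $[g,t]\in Y(\OO_v)$ with $v(t)>0$, and then $v(t)=n$. The points of $Y(k_v)$ above $y$ correspond to the fixed points of $\rho_y$. Each is of the form $[g,t]$ with $t\in D(\rho)k_v^{*h}$, where $(g,t)$ is unique up to replacing it by $(g\lambda(a)^{-1},a^ht)$. We can arrange $v(t)=n$ exactly when the congruence holds, and this determines $gG(\OO_v)$. This gives (ii).

For (iii), lift $\rho$ to $\GSp(W)(\OO_v)$ as in Theorem \ref{tOrbits}, and let $\OO'$ be the ring of integers of the tame extension that it cuts out. The vectors in $W(\OO')$ fixed by all $\rho(\sigma)\sigma$ span an $\OO'$-lattice containing $\mathfrak p_vW(\OO')$. Rescaling a symplectic basis of the fixed lattice gives a similitude $b$ with $\rho(\sigma)\sigma(b)=b$, such that $b$ and $b^{-1}$ have bounded denominators. Take $y=b^{-1}x(1)$.
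\end{proof}

Call $\rho$ \emph{admissible} at $v$ if the image of inertia has order prime to $\ell$. An admissible ramified $\rho$ has exactly one fixed point. Put $A_v=\bigcup_{n<h}A_{v,n}$. By Lemma \ref{lLocal}, $O_\rho(1_{A_v})$ is the indicator function of admissibility, and $n_v(y)=j_v(D(\rho_y))$ on $A_v$.

Let $\mu_v$ be the natural probability measure on $X(\OO_v)$. The complement $E_v$ of $A_v$ is defined modulo $\mathfrak p_v^h$, and $\mu_v(E_v)\ll q_v^{-2}$. The measure $q_v^{n_v}\mu_v$ is proportional to the $G(k_v)$-invariant measure $|\delta^{-1}|_v$. Hence, for $\phi$ supported where $n_v=n$,
\begin{equation}\label{eMass}
\int\phi\,d\mu_v=\mu_v(A_{v,0})\,q_v^{-n}\sum_{\rho}\frac{O_\rho(\phi)}{|\Aut\rho|},
\end{equation}
the sum running over conjugacy classes. In particular $\mu_v(A_v)=\mu_v(A_{v,0})m_v$, where
\[
m_v=1+q_v^{-1}+\dots+q_v^{1-h}.
\]

\section{Analytic prerequisites}

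The letters $\eta$ and $A$ denote small and large positive constants, which may change from line to line. Implied constants may depend on $k$, $S$ and $\epsilon$.

\subsection{Rational points on flag varieties}
Fix metrics on $-K_X$ that are invariant under maximal compact subgroups of the $J(k_v)$ and come from the integral model outside $S$. Let $\htt$ be the resulting height. For $y\in X^\circ(\A)$ put $\htt(y)=\prod_v\|\delta(y_v)\|_v^{-1}$, which agrees with the height on rational points. If $\Pl$ denotes the Pl\"ucker height of a subspace, then $\htt(L)\asymp\Pl(L)^h$.

We shall use the following form of the convergence of Eisenstein series \cite{FMT}. On a flag variety over $k$, with anticanonical height $H_{-K}$ and any ample height $H'$,
\begin{equation}\label{eConv}
\sum_yH_{-K}(y)^{-1}H'(y)^{-\epsilon}<\infty .
\end{equation}

The next statement is an effective form of Peyre's equidistribution theorem \cite{Peyre}. Let $\tau_S$ be the measure on $X(k_S)$ defined by our metrics.

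\begin{proposition}\label{pEqui}
There are $c_S>0$ and an integer $m$ with the following property. Let $R\ge2$, and let $f$ be a function on $X(k_S)\times\mathbb R_{>0}$ supported where $1/R\le t\le R$. Suppose that $f$ has a fixed level at the finite places of $S$, and that its derivatives of order at most $m$ in the other variables are bounded by $R$. Let $\mathfrak q$ be prime to $S$, and let $\psi:X(\OO_S/\mathfrak q)\to[0,1]$ have mean $\overline\psi$. Then
\[
\sum_{y\in X(k)}f\Bigl(y,\frac{\htt(y)}B\Bigr)\psi(y)=c_SB\,\overline\psi\int f\,d\tau_S\,dt+O\bigl((R\,\mathrm N\mathfrak q)^AB^{1-\eta}\bigr).
\]
\end{proposition}

\begin{proof}
Write $X=J/P$. The left side is the value at the identity of $\Theta(g)=\sum_{\gamma\in J(k)/P(k)}F(g\gamma)$, where $F$ is a function on $J(\A)/P(\A)^1$. It is left invariant under a compact open subgroup $K_{\mathfrak q}$ of index $O(\mathrm N\mathfrak q^A)$ in a fixed one. By strong approximation, $K_{\mathfrak q}\backslash J(\A)/J(k)$ is the quotient of $J(k_\infty)$ by an irreducible lattice. The simple factors of $J(k_\infty)$ have property (T), so matrix coefficients on this quotient decay exponentially, uniformly in $\mathfrak q$.

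Let $\beta$ be a smooth bump of mass one and radius $r$ at the identity. By \eqref{eConv}, replacing $\Theta(1)$ by $\int\Theta\beta$ costs $O(rR^AB^{1+\epsilon})$. Let $a_t$ be the real one-parameter subgroup in the center of a Levi factor, embedded diagonally at the infinite places, on which the modulus character of $P$ equals $t$. Unfolding and the Iwasawa decomposition give
\[
\int\Theta\beta=\mathrm{const}\int_{\mathbf K}\int_0^\infty F(\kappa a_t)\int_{P(\A)^1/P(k)}\beta(\kappa a_tp)\,dp\,dt\,d\kappa ,
\]
where $\mathbf K$ is the maximal compact subgroup.

The finite measure $dp$ is invariant under the horospherical subgroup expanded by $a_t$. We may therefore insert an average over a small ball in that subgroup and apply the thickening argument of \cite[\S2.4]{KM}. Where the injectivity radius at $p$ is at least $r'$, this replaces $\beta$ by its mean with error $O((\mathrm N\mathfrak q/rr')^At^{-\eta})$. By reduction theory the remaining $p$ have measure $O(r'^{\eta})$, and there we bound $\beta$ trivially. Since $t\ge B/R$, it suffices to take $r'$ to be a small power of $B$, and $r$ a small power of $r'$.
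\end{proof}

\begin{lemma}\label{lThin}
Suppose that a subset of $X(k)$ avoids a fixed positive proportion of $X(\F_v)$ for all large $v$. Then it has $O(B^{1-\eta})$ points of height at most $B$.
\end{lemma}

\begin{proof}
This is Tur\'an's sieve. Work in a dyadic range of heights, with a smooth majorant. By Proposition \ref{pEqui}, the events that $y$ reduces into the avoided set at $v$, for $q_v\le Z$, are pairwise independent up to $O(Z^AB^{-\eta})$. By Chebyshev's inequality, the proportion of $y$ for which none occurs is $O(Z^{-1}\log Z+Z^AB^{-\eta})$. Take $Z$ to be a small power of $B$.
\end{proof}

\subsection{The geometric sieve}
We need an analogue for $X$ of Ekedahl's sieve \cite{Ek}. For quadrics, see \cite{BHB}.

\begin{proposition}\label{pSieve}
For $2\le Z\le B$, the number of $y\in X(k)$ with $\htt(y)\le B$ that reduce into $\Sigma$ at some $v\notin S$ with $q_v>Z$ is $O(B^{1+\epsilon}Z^{-\eta})$.
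\end{proposition}

\begin{proof}
We count $L$ with $\Pl(L)\le C$, where $C^h\asymp B$. After decreasing $\eta$ we may assume that $Z$ is large and that $Z\le C^{1/\ell}$. Put $\theta=Z^{1/\ell^4}$.

An isotropic subspace $I$ of dimension $\ell-2$ defines a line $X_I=\{L\in X:L\supset I\}$. As $\Sigma$ has codimension at least two, the lines meeting $\Sigma$ form a proper closed subset of the variety of lines. So the points all of whose lines meet $\Sigma$ form a proper closed subset of $X$, which we discard by Lemma \ref{lThin}.

We also discard those $L$ containing a one-dimensional subspace $L_1$ with $\Pl(L_1)\le C^{1/\ell}/\theta$. The anticanonical height of the flag $L_1\subset L$ is $\Pl(L_1)^\ell\Pl(L)^{\ell-2}$, so by \eqref{eConv} there are $O(B^{1+\epsilon}\theta^{-\ell})$ of them. By Minkowski's second theorem, every remaining $L$ has a basis of integral vectors, with balanced archimedean norms of product $O(C^{1/\ell}\theta^\ell)$, that spans a sublattice of bounded index.

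Put $\Sigma_0=\Sigma$, and let $\Sigma_{i+1}$ be the singular locus of the reduced variety $\Sigma_i$. Suppose that $L$ reduces at $v$ into $\Sigma_i\setminus\Sigma_{i+1}$. The directions of the lines through $L$ are the decomposable elements of $\bigwedge^2L^*$, and these span. Hence, modulo $v$, some line through $L$ is not contained in $\Sigma_i$.

Consider $\ell-2$ linear combinations of our basis, with span $I$. We ask that they be independent modulo $v$, that $X_I\not\subset\Sigma_i$ modulo $v$, and that $X_I\cap\Sigma=\emptyset$ over $\overline k$. Each condition holds outside the zero set of a non-zero polynomial of bounded degree. So all three can be met with bounded integer coefficients, and then
\[
\Pl(I)\ll U:=C^{1-2/\ell}\theta^{\ell^2}.
\]

Now fix such an $I$. There are $O(\log B)$ places at which the reduction of $X_I$ meets $\Sigma$, and at each of them there are $O(1)$ possible reductions of $L$. In the spinor embedding, $X_I$ comes from a rank two lattice of covolume $\asymp\Pl(I)$, and $L$ has height $O(C^{1/2})$. Prescribing the reduction at $v$ gives a sublattice of index $q_v$. It contains $O(1+C/(q_v\Pl(I)))$ projective points of this height: as soon as there are two, the number of lattice points is bounded by the volume.

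The anticanonical height of $I$ is $\Pl(I)^{\ell+1}$. By \eqref{eConv}, the total is therefore
\[
\ll B^\epsilon\bigl(U^{\ell+1}+CU^\ell/Z\bigr)\ll B^{1+\epsilon}Z^{-1/2}.\qedhere
\]
\end{proof}

\subsection{The cusp}
Write $[G]=G(k)\backslash G(\A)$. Let $\mathcal A$ be the positive chamber in the real split torus, embedded diagonally at the infinite places, and let $\varrho$ be the sum of the positive roots of $G$. Reduction theory gives a compact set $\Omega$ with $G(\A)=G(k)\mathcal A\Omega$ and
\begin{equation}\label{eSiegel}
\int_{[G]}f\ll\int_{\mathcal A}\sup_{\omega\in\Omega}f(a\omega)\,|\varrho(a)|^{-1}\,da\qquad(f\ge0).
\end{equation}
We take $S$ so large that $\Omega$ is integral outside $S$. Let $[G]_R$ be the image of $\{a\omega:\|a\|\le R\}$. Its complement has volume $O(R^{-\eta})$.

The next proof constructs a finite set $\mathcal D\subset k^*/k^{*h}$, in which we also include $1$. Call $\rho:G_k\to\Aff_\ell$ \emph{essential} if it fixes no point of $\F_\ell$ and $D(\rho)\notin\mathcal D$. Call $y\in X^\circ(k)$ essential if $\rho_y$ is.

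\begin{proposition}\label{pCusp}
The integral of $\#\{y\text{ essential}:\htt(g^{-1}y)\le B\}$ over $g\in[G]$ is $O(B^{1+\epsilon})$. Its integral over $[G]\setminus[G]_R$ is $O(B^{1+\epsilon}R^{-\eta})$.
\end{proposition}

\begin{proof}
Cut $\mathcal A$ into finitely many rational cones, each contained in a closed Weyl chamber of $\mathrm{SO}(V)$. Fix a cone and a Bruhat cell $\mathcal C=\mathcal Uy_0$ for the corresponding Borel subgroup. Here $y_0$ is fixed by the maximal torus, and the unipotent group $\mathcal U$ acts simply transitively. Let $\alpha$ be the sum of the weights on $T_{y_0}\mathcal C$, and let $-\nu$ be the sum of the weights on the normal space.

Conjugation by $a^{-1}$ keeps compact subsets of $\mathcal U(\A)$ bounded, for $a$ in the cone. So $\sum_{y\in\mathcal C(k)}\htt(a^{-1}y)^{-s}$ is comparable to the corresponding integral over $\mathcal U(\A)$; here the twisted height is defined on all of $X(k)$ by translating the metrics. The substitution $u\mapsto aua^{-1}$ and \eqref{eConv} give, for $s>1$,
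\[
\sum_{y\in\mathcal C(k)}\htt(a^{-1}y)^{-s}\ll_s|\alpha(a)|\,|(\alpha-\nu)(a)|^{-s}.
\]
Take $s=1+\epsilon$. Then $\mathcal C$ contributes $O(B^{1+\epsilon}|\nu(a)|\,\|a\|^{A\epsilon})$ points. By \eqref{eSiegel}, it suffices to prove that
\begin{equation}\label{eStrict}
\langle\nu,\xi\rangle<\langle\varrho,\xi\rangle
\end{equation}
whenever $\mathcal C$ contains an essential point and the cocharacter $\xi$ spans an edge of the cone.

Grade $\mathfrak g=\mathrm{Lie}\,G$ and $\mathfrak j=\mathfrak{so}(V)$ by $\xi$. Let $P_\xi$ be the parabolic subgroup with Lie algebra $\mathfrak j_{\ge0}$. Put $Q=P_\xi\cap G$ and $\mathcal Z=P_\xi y_0\supseteq\mathcal C$. The dimension of $T_yX/\mathfrak j_{\ge-i}y$ is constant on $\mathcal Z$. Evaluating at $y_0$, we find for $y\in\mathcal Z$ that
\[
\langle\nu,\xi\rangle=\sum_{i\ge0}\dim\bigl(T_yX/\mathfrak j_{\ge-i}y\bigr),\qquad
\langle\varrho,\xi\rangle=\sum_{i\ge0}\dim\bigl(\mathfrak g/\mathfrak g_{\ge-i}\bigr).
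\]
For $y\in X^\circ$ the map $\mathfrak g\to T_yX$ is bijective. Hence each term in the first sum is at most the corresponding term in the second.

Suppose that equality holds. The term $i=0$ shows that $\dim Q=\dim\mathcal Z$, so $\mathcal Z\cap X^\circ$ is a single $Q$-orbit. Take a $k$-point $y$ of it, and let $N\subset\Aff_\ell$ be its stabilizer in $Q$. The image of $\rho_y$ normalizes $N$. We distinguish three cases.
\begin{enumerate}
\item[(i)] Suppose that $N$ consists of translations. Then all $k$-points of $\mathcal Z\cap X^\circ$ have the same $D$. We put this class in $\mathcal D$.
\item[(ii)] Suppose that $N\ne1$ has order prime to $\ell$. Then $N$ has a unique fixed point in $\F_\ell$, which $\rho_y$ must fix. So $y$ is not essential.
\item[(iii)] Suppose that $N$ strictly contains the translations. Conjugate $y$ to \eqref{eL}. An isotropic subspace of $W$ preserved by $Q$ is a sum of eigenlines of $u$. Its index set is stable under $N/\langle u\rangle$ and disjoint from its negative. So $\ell=7$, and $Q$ stabilizes the Lagrangian with index set $\pm\{1,2,4\}$. Then $P_\xi$ is the stabilizer of an isotropic sum of three weight lines in $V$. This sum meets \eqref{eL} trivially, so $\mathcal Z$ is open in $X$. This contradicts $\dim Q=\dim\mathcal Z$.
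\end{enumerate}
There are finitely many pairs $(\mathcal C,\xi)$, so $\mathcal D$ is finite, and \eqref{eStrict} follows.
\end{proof}

\section{Study of the basic sum}

Let $S'\supseteq S$ be finite and put $\mathcal Q=\prod_{v\in S'\setminus S}q_v$. Prescribe a conjugacy class $\rho_v$ for each $v\in S'$. Let $\mathcal N(B)$ be the sum of $1/|\Aut\rho|$ over the essential classes $\rho$ that restrict to the $\rho_v$, are admissible outside $S'$, and satisfy $\prod_{v\notin S'}H_v(\rho)\le B$.

\begin{proposition}\label{pBasic}
There is $\kappa_S>0$, independent of $S'$ and of the $\rho_v$, such that
\[
\mathcal N(B)=\kappa_SB\prod_{v\in S'}\frac1{|\Aut\rho_v|}\prod_{v\in S'\setminus S}\frac1{m_v}+O\bigl(\mathcal Q^AB^{1-\eta}\bigr).
\]
\end{proposition}

The proof occupies this section.

\subsection{Averaging}
For $v\in S$, give $G(k_v)$ the Haar measure obt"ained by pulling back $|\delta^{-1}|_v$. Choose a smooth function $\phi_v\ge0$, compactly supported on the orbit attached to $\rho_v$, with orbital integral $1$. Then $\int\phi_v|\delta^{-1}|_v=1/|\Aut\rho_v|$. Only finitely many such functions are needed.

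For $v\notin S$, give $G(\OO_v)$ volume $1$. If $v\in S'\setminus S$, take a point $y_v$ as in Lemma \ref{lLocal}(iii), and let $\phi_v$ be the multiple of the indicator function of $G(\OO_v)y_v$ with $O_{\rho_v}(\phi_v)=1$. It is at most $1$, and by Hensel's lemma it is defined modulo a bounded power of $\mathfrak p_v$. Put
\[
B'=B\prod_{v\in S'\setminus S}q_v^{n_v(y_v)}\le B\mathcal Q^A .
\]
Let $\Phi$ be the function on $X^\circ(\A)$ equal to $\prod_{v\in S'}\phi_v$ where $\prod_{v\notin S}q_v^{n_v}\le B'$, and zero elsewhere. We have $\htt\ll B'$ on its support. For a condition $\mathcal P$ on the components outside $S'$, define
\[
\mathcal I(\mathcal P)=\int_{[G]}\ \sum_{y\text{ essential}}(\Phi1_{\mathcal P})(g^{-1}y)\,dg .
\]
By Theorem \ref{tOrbits}, this unfolds to
\begin{equation}\label{eUnfold}
\mathcal I(\mathcal P)=\sum_{\rho\text{ essential}}\frac1{|\Aut\rho|}\int_{G(\A)}(\Phi1_{\mathcal P})(g^{-1}y_\rho)\,dg .
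\end{equation}
For an adelic point, let $\mathfrak e$ be the product of the $v\notin S'$ at which it lies in $E_v$. Then Lemma \ref{lLocal} gives
\[
\mathcal N(B)=\mathcal I(\mathfrak e=1).
\]
Proposition \ref{pCusp} gives the trivial bound $\mathcal I(\mathcal P)\ll B'^{1+\epsilon}$. We may therefore assume that $\mathcal Q$ is at most a small power of $B$.

\subsection{Small moduli}
Let $\mathfrak d$ be squarefree and prime to $S'$. We claim that
\begin{equation}\label{eSmall}
\mathcal I(\mathfrak d\mid\mathfrak e)=\mathcal M\prod_{v\mid\mathfrak d}\mu_v(E_v)+O\bigl((\mathcal Q\,\mathrm N\mathfrak d)^AB^{1-\eta}\bigr),
\end{equation}
where
\[
\mathcal M=c_S\,\mathrm{vol}([G])\,B\prod_{v\in S'}\frac1{|\Aut\rho_v|}\prod_{v\in S'\setminus S}\mu_v(A_{v,0}).
\]
By Proposition \ref{pCusp}, restricting to $[G]_R$ costs $O(B'^{1+\epsilon}R^{-\eta})$. Write $g\in[G]_R$ as $a\omega$ with $\|a\|\le R$. Then $g$ is integral outside $S$, and only points with $\htt(y)\ll R^AB'$ occur.

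We may add back the inessential points, at a cost of $O(R^AB'^{1-\eta})$. Indeed, for such a point either no Frobenius element is a non-trivial translation, or the linear part of $\rho_y$ is one of finitely many characters. By \eqref{eMass}, Lemma \ref{lThin} applies in each case.

For $y\in X^\circ(k)$ we have
\[
\prod_{v\notin S}q_v^{n_v(y)}=\htt(y)\prod_{v\in S}\|\delta(y)\|_v ,
\]
and the last product is $\gg R^{-A}$ on the support of the summand. We approximate the cutoff from above and below by smooth functions, discard small heights with \eqref{eConv}, and apply Proposition \ref{pEqui}. Integration in $t$ turns $\tau_S$ into $B'\prod_{v\in S}|\delta^{-1}|_v$. This measure is $G(k_S)$-invariant, so the main term does not depend on $g$. By \eqref{eMass}, it is the main term of \eqref{eSmall} divided by $\mathrm{vol}([G])$. The error is $O((R\mathcal Q\,\mathrm N\mathfrak d)^AB^{1-\eta})$. Taking $R$ to be a small power of $B$ proves the claim.

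\subsection{Large primes}
For $2\le Z\le B$ we claim that
\begin{equation}\label{eLarge}
\mathcal I(\mathfrak e\text{ has a prime factor of norm}>Z)\ll B'^{1+\epsilon}Z^{-\eta}.
\end{equation}
Suppose first that the point is not regular at such a prime. By Propositions \ref{pSieve} and \ref{pCusp}, the contribution is $O(B'^{1+\epsilon}(R^AZ^{-\eta}+R^{-\eta}))$, and we take $R$ to be a small power of $Z$.

Otherwise the point lies in $A_{v,j+mh}$, with $0\le j<h$ and $m\ge1$. Lemma \ref{lLocal} gives
\[
O_\rho(1_{A_{v,j+mh}})\le\ell\,O_\rho(1_{A_{v,j}}).
\]
Inserting this in \eqref{eUnfold} replaces $B'$ by $B'/q_v^{mh}$. By the trivial bound, these points contribute
\[
\ll\sum_{q_v>Z}\sum_{m\ge1}(B'/q_v^{mh})^{1+\epsilon}\ll B'^{1+\epsilon}Z^{-1}.
\]

\subsection{The final step}
On the support of $\Phi$ we have $\mathrm N\mathfrak e\le B'$. Hence
\[
1_{\mathfrak e=1}=\sum_{\mathfrak d\mid\mathfrak e,\ \mathrm N\mathfrak d\le Z^2}\mu(\mathfrak d)+O\bigl(B^\epsilon1_{\mathrm N\mathfrak e>Z^2}\bigr).
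\]
If $\mathrm N\mathfrak e>Z^2$, then $\mathfrak e$ has a prime factor of norm greater than $Z$, or a divisor with norm in $(Z,Z^2]$. From \eqref{eSmall}, \eqref{eLarge} and $\mu_v(E_v)\ll q_v^{-2}$ we obtain
\[
\mathcal N(B)=\mathcal M\prod_{v\notin S'}\mu_v(A_v)+O\bigl(\mathcal Q^A(Z^AB^{1-\eta}+B^{1+\epsilon}Z^{-\eta})\bigr).
\]
Take $Z$ to be a small power of $B$. This proves Proposition \ref{pBasic}, with
\[
\kappa_S=c_S\,\mathrm{vol}([G])\prod_{v\notin S}\mu_v(A_v).
\]

\section{Study of the remaining sums}

\subsection{Selmer groups and the leading constant}
Let $M_D$ be $\F_\ell$ with $G_k$ acting by $\chi_D$. For $v\in S$, fix $D_v\in k_v^*/k_v^{*h}$ and a subgroup $\mathcal L_v\subseteq H^1(k_v,M_{D_v})$. Let $\mathcal F(B)$ be the set of $D$ with these localizations and with $\prod_{v\notin S}q_v^{j_v(D)}\le B$. Let $\Sel(D)\subset H^1(k,M_D)$ consist of the classes that are unramified outside $S$ and lie in $\mathcal L_v$ for $v\in S$. Put
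\[
\mathfrak u=\prod_{v\in S}\frac{|\mathcal L_v|}{|H^0(k_v,M_{D_v})|}.
\]

\begin{proposition}\label{pSelmer}
The average of $|\Sel(D)|$ over $\mathcal F(B)$ is $1+\mathfrak u+O(B^{-\eta})$. Furthermore,
\begin{equation}\label{eKappa}
\kappa_S=\frac{\zeta_k^*(1)}h\prod_{v\in S,\ v\nmid\infty}(1-q_v^{-1})\prod_{v\notin S}(1-q_v^{-1})m_v .
\end{equation}
\end{proposition}

\begin{proof}
Denote the right side of \eqref{eKappa} by $\kappa$. Since $\OO_S$ is principal, the map $\OO_S^*/\OO_S^{*h}\to\prod_{v\in S}k_v^*/k_v^{*h}$ is injective. Its cokernel is a generalized ideal class group of order $h^{2|S|}/h^{|S|}$. Thus $\mathcal F(B)$ corresponds to the $h$-free ideals of $\OO_S$ of norm at most $B$ in one class of this group. Counting ideals in ray classes gives
\[
|\mathcal F(B)|=h^{1-|S|}\kappa B+O(B^{1-\eta}).
\]

Cocycles with values in $M_D$ are the same as homomorphisms to $\Aff_\ell$ with linear part $\chi_D$. At $v\notin S$, the class is unramified exactly when the homomorphism is admissible; note that $H^1(k_v,M_D)=0$ if $\chi_D$ is ramified. With the weights $1/|\Aut\rho|$, the non-zero classes in $\Sel(D)$ have total mass $(|\Sel(D)|-1)/h$ for $D\ne1$. The classes in $\mathcal L_v$ have total mass $|\mathcal L_v|/(h|H^0(k_v,M_{D_v})|)$. So Proposition \ref{pBasic} shows that the average is
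\[
1+\gamma\mathfrak u+O(B^{-\eta}),\qquad\gamma=\kappa_S/\kappa .
\]

We determine $\gamma$ by duality. The Cartier dual of $M_D$ is the module $M_{D_0D}$ formed with the other isomorphism $\iota$, for a fixed $S$-unit $D_0$. For all but finitely many $D$, neither module has invariants. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} then reads
\[
|\Sel(D)|=\mathfrak u\,|\Sel^\perp(D)|,
\]
where $\Sel^\perp$ is defined by the dual local conditions. The average of $|\Sel^\perp(D)|$ tends to $1+\gamma'/\mathfrak u$, where $\gamma'$ is independent of the $\mathcal L_v$. Hence $1+\gamma\mathfrak u=\mathfrak u+\gamma'$. Two choices of local conditions with different $\mathfrak u$ give $\gamma=1$.
\end{proof}

\subsection{Proof of Theorem \ref{tMain}}
The fields correspond to conjugacy classes of surjections $\rho:G_k\to\Aff_\ell$, and these have $\Aut\rho=1$. Let $\mathfrak f$ be the product of the places outside $S$ at which $\rho$ is not admissible.

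Given $D$ and $\mathfrak f$, there are at most $\ell^{\omega(\mathfrak f)}|\Sel(D)|$ classes, where $\Sel(D)$ is defined with no conditions at $S$. By Proposition \ref{pSelmer}, the terms with $\mathrm N\mathfrak f>Z$ contribute
\[
\ll\sum_{\mathrm N\mathfrak f>Z}\ell^{\omega(\mathfrak f)}\frac B{\mathrm N\mathfrak f^{\,w}}\ll BZ^{1-w+\epsilon}.
\]
Among the remaining terms, those with $D\in\mathcal D$ contribute $O(Z^{1+\epsilon})$. All other surjections are essential.

Conversely, if $\rho$ is essential but not surjective, then $D(\rho)$ is a $d$-th power for some prime $d\mid h$. By Proposition \ref{pBasic}, being a $d$-th power at a further place $v$ has probability at most $1/2+o(1)$, and these events are pairwise independent up to the error term. As in Lemma \ref{lThin}, such $\rho$ contribute $O(Z^AB^{1-\eta})$.

It remains to apply Proposition \ref{pBasic} with $S'=S\cup\{v:v\mid\mathfrak f\}$, and to sum over $\mathfrak f$ and the local classes. For $v\notin S$, the admissible classes contribute $m_v$ to $\tau_v$, and the others contribute $O(q_v^{-w})$. Hence
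\[
N(\Aff_\ell,B)=\kappa_SB\prod_{v\in S}\tau_v\sum_{\mathrm N\mathfrak f\le Z}\ \prod_{v\mid\mathfrak f}\frac{\tau_v-m_v}{m_v}+O\bigl(Z^AB^{1-\eta}+BZ^{1-w+\epsilon}\bigr).
\]
Complete the sum, insert \eqref{eKappa}, and take $Z$ to be a small power of $B$. \qed

\subsection{Proof of Theorem \ref{tSelmer}}
For one choice of $\iota$ and a fixed $S$-unit $D_0$, we have $E_D[\pi]\cong M_{D_0D}$. At $v\notin S$, either $E_D$ has good reduction or $H^1(k_v,E_D[\pi])=0$. In both cases the Selmer condition is the unramified one.

Split the family according to the classes of $D$ at $S$. The endomorphism $\pi$ acts on the Lie algebra as multiplication by $\pi\in k$. Comparing Haar measures and using the product formula gives
\[
\mathfrak u=\prod_{v\in S}\frac{|E_D(k_v)/\pi E_D(k_v)|}{|E_D(k_v)[\pi]|}=\prod_{v\in S}|\pi|_v^{-1}=1 .
\]
Proposition \ref{pSelmer} now gives the average $2+O(B^{-\eta})$.

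A non-zero Selmer group has at least $\ell$ elements, so $\Sel_\pi(E_D/k)\ne0$ on a set of upper density at most $1/(\ell-1)$. The dual Selmer group is $\Sel_{\overline\pi}(E_D/k)$. Since $\mathfrak u=1$, it has the same size for all but finitely many $D$. Finally $\Sel_\ell=\Sel_\pi\oplus\Sel_{\overline\pi}$, which completes the proof. \qed

\end{document}
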